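\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On interior regularity for Monge-Amp\`ere type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine, in every dimension, which optimal transportation and prescribed Jacobian equations of Monge-Amp\`ere type admit interior second derivative estimates. The necessary and sufficient condition lies between the conditions A3 and A3w: the matrix function must be regular, and there must be no segment along which it degenerates in two independent parallel directions. When the largest number of such directions is $m\ge2$, the critical regularity of the data in the Dirichlet problem is $C^{1,1-2/(m+1)}$, as for the standard equation in dimension $m+1$. We also characterize the regular equations whose solutions are all continuously differentiable.
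\end{abstract}

\maketitle

\section{Introduction}

Our subject is the interior regularity of solutions of Monge-Amp\`ere type equations
\begin{equation}\label{eq}
\det w[u]=B(x,u,Du),\qquad w[u]=D^2u-A(x,u,Du),
\end{equation}
in dimension $n\ge2$. Here $A$ is a smooth symmetric matrix function and $B$ is a smooth positive function on an open set $\mathcal U\subset\mathbb R^n\times\mathbb R\times\mathbb R^n$, whose points are written $(x,z,p)$. A function $u\in C^2$ is called elliptic if $w[u]>0$. As in \cite{Tru06,JTY}, we call $A$ \emph{regular}, or say that A3w holds, if
\begin{equation}\label{A3w}
A_{ij,kl}\,\xi_i\xi_j\eta_k\eta_l\ge0\quad\text{in }\mathcal U,\text{ for all }\xi\perp\eta,
\end{equation}
where $A_{ij,kl}=D_{p_k}D_{p_l}A_{ij}$. Condition A3 asks for strict inequality when $\xi,\eta\ne0$.

Ma, Trudinger and Wang \cite{MTW} proved that A3 implies an interior bound for $D^2u$, with no boundary condition. Some hypothesis is needed, in view of the Heinz-Lewy example \cite{Schulz}, and Loeper \cite{Loeper} showed that A3w is necessary in optimal transportation. For the standard boundary value problems A3w is also sufficient; see Trudinger and Wang \cite{TW} for the second boundary value problem and Jiang, Trudinger and Yang \cite{JTY} for the Dirichlet problem. Rougher data are treated in \cite{FKM,GK}, and very recently in \cite{JLLS,OAI}. These results all use boundary conditions or other global information, while the Pogorelov estimate of Liu and Trudinger \cite{LT} presupposes strict convexity. Indeed, for $A\equiv0$ the interior estimate holds when $n=2$, by Heinz \cite{Heinz}, and fails when $n\ge3$, by Pogorelov \cite{Pog}. The two dimensional theory has been carried over to A3w in \cite{FL,Rankin}. In higher dimensions A3 has remained, as far as we know, the only general sufficient condition for interior regularity.

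We find the exact condition, for all equations \eqref{eq} which come from a prescribed Jacobian equation. This class is most easily described in terms of $A$. Call a function $g$ \emph{$A$-affine} if $w[g]=0$, and call $A$ \emph{integrable} if each point of $\mathcal U$ is the one-jet of a locally defined $A$-affine function. In optimal transportation with cost $c$, the $A$-affine functions are $c(\cdot,y)+\text{const}$. The general prescribed Jacobian equation is discussed in Section 4.

Let $A$ be integrable and $g$ be $A$-affine. A \emph{variation} of $g$ is a solution $\phi$ of the linearized system
\[
D^2\phi=A_z(x,g,Dg)\,\phi+A_{p_k}(x,g,Dg)\,D_k\phi .
\]
Locally the variations form a space of dimension $n+1$. A \emph{$g$-segment} is an arc $S$ on which $n-1$ linearly independent variations vanish. In optimal transportation these are the usual segments of \cite{MTW}, the arcs mapped to straight lines by $D_yc(\cdot,y)$. For regular $A$, we define the \emph{nullity} of $S$ to be the dimension of the space of variations $\phi$ such that
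\begin{equation}\label{null}
\phi=0,\qquad A_{ij,kl}(x,g,Dg)\,\xi_i\xi_j\,D_k\phi\,D_l\phi=0\qquad\text{at every point of }S,
\end{equation}
where $\xi$ is tangent to $S$. We write $m(A)$ for the largest nullity of any $g$-segment, however short, for any $g$. Thus $m(A)=0$ under A3, and $m(A)=n-1$ if $A\equiv0$.

Weak solutions are understood as follows. Let $u$ be locally semiconvex, with subdifferential $\partial u$, and suppose its one-jets $(x,u(x),p)$, $p\in\partial u(x)$, lie in $\mathcal U$. We call $u$ a \emph{viscosity subsolution} if $w[\varphi]\ge0$ and $\det w[\varphi]\ge B$ at every point where a $C^2$ function $\varphi$ touches $u$ from above. It is a \emph{viscosity solution} if also $\det w[\varphi]\le B$ at every point where an elliptic $\varphi$ touches $u$ from below. Throughout, $K$ denotes a compact subset of $\mathcal U$ whose slices $\{p:(x,z,p)\in K\}$ are convex.

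\begin{theorem}\label{T1}
Let $A$ be integrable. Then the following are equivalent.
\begin{enumerate}
\item[(i)] $A$ is regular and $m(A)\le1$.
\item[(ii)] For every $K$ and $\rho>0$, each smooth elliptic solution of \eqref{eq} in a ball $B_\rho(x_0)$, with one-jets in $K$, satisfies
\[
|D^2u(x_0)|\le C,
\]
where $C$ depends only on $A$, $K$, $\rho$ and a bound on $K$ for $\log B$ and its derivatives up to order two.
\item[(iii)] For every smooth positive $B$, every viscosity solution of \eqref{eq} is smooth.
\end{enumerate}
\end{theorem}

In particular the interior estimate holds if, for each $\xi\neq0$, the quadratic form in $\eta\in\xi^\perp$ given by \eqref{A3w} is nonnegative with at most one zero eigenvalue. For integrable $A$ this contains both the estimate of \cite{MTW} and the two dimensional theory. It also covers the borderline cost $-|x-y|^{-2}$ in all dimensions.

When (i) fails because $m(A)\ge2$, the number $m(A)+1$ takes over the role of the dimension. For $A\equiv0$ the next theorem gives the classical exponent $1-2/n$ of \cite{Pog,Urbas,Caf90}.

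\begin{theorem}\label{T2}
Let $A$ be integrable and regular, with $m=m(A)\ge2$, and put $\alpha_m=1-\frac2{m+1}$. Let $B$ be any smooth positive function.
\begin{enumerate}
\item[(a)] For each $K$ there is $r_0>0$ with the following property. If $u\in C^{0,1}(\bar B_r)$ is a viscosity solution in a ball of radius $r\le r_0$, with one-jets in $K$, and $u|_{\partial B_r}\in C^{1,\alpha}$ for some $\alpha>\alpha_m$, then $u\in C^\infty(B_r)$. In particular every $C^{1,\alpha}$ viscosity solution, in any domain, is smooth.
\item[(b)] For some $K$ there are, in arbitrarily small balls, viscosity solutions with one-jets in $K$ and boundary values in $C^{1,\alpha_m}$, which are not $C^{1,\alpha}$ near the centre for any $\alpha>\alpha_m$.
\end{enumerate}
\end{theorem}

Differentiability has its own criterion. By a \emph{crease} we mean a pair of $A$-affine functions $g_0,g_1$ and an arc $S$ with the following properties. The two functions agree on $S$, and $S$ is a segment of nullity at least two for each of them. Moreover, at some interior point $x_0$ of $S$ their one-jets are distinct and are joined by a straight segment in $\mathcal U$.

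\begin{theorem}\label{T3}
Let $A$ be integrable and regular, and let $B$ be smooth and positive. Then all viscosity solutions of \eqref{eq} are of class $C^1$ if and only if $A$ has no crease.
\end{theorem}

The mechanism behind these results is the following. If a solution agrees with an $A$-affine support along a segment, then positivity of the form \eqref{A3w} at some point of the segment forces quadratic growth in the corresponding transverse directions, so that only the null directions can carry a singularity. One null direction is not enough, for the same reason as in the plane. Two always suffice, because a smooth nonnegative function whose Hessian vanishes at a zero is of fourth order there, and this is exactly what Pogorelov's three dimensional example can absorb.

The paper is arranged as follows. In Section 2 we introduce a normal form and collect the convexity lemmas, the Pogorelov estimate and the local solvability that we need. Section 3 contains the main estimates along contact segments, and the proofs of the regularity assertions in Theorems \ref{T1}--\ref{T3}. In Section 4 we construct the singular solutions which complete the proofs, and then turn to optimal transportation and prescribed Jacobian equations.

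\section{Pogorelov type estimates}

The results of this section are local versions of known ones. We include proofs because we need them without global hypotheses on $A$ and without monotonicity in $z$. In Sections 2 and 3, $A$ is integrable and regular.

Fix $(x_0,z_0)$ and a compact convex set $P$ such that $\mathcal P=\{(x_0,z_0)\}\times P\subset\mathcal U$. We work in a small ball $B_r=B_r(x_0)$, with functions on $\bar B_r$ whose one-jets lie in a small neighbourhood of $\mathcal P$. This costs no generality. A viscosity subsolution is of this kind near $x_0$, with $P=\partial u(x_0)$. So is a function with one-jets in $K$, with $P$ a slice of $K$, and then by compactness the admissible radius can be chosen uniformly. An $A$-affine function is determined by one of its one-jets, through ordinary differential equations along rays. For jets near $\mathcal P$ it therefore exists on $\bar B_r$ and depends smoothly on the jet.

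Let $g$ be $A$-affine. Let $\phi_0,\phi_1,\dots,\phi_n$ be the variations having the same one-jets at $x_0$ as the constant $1$ and the components of $x-x_0$. Put
\begin{equation}\label{nc}
\tilde x_i=\frac{\phi_i}{\phi_0},\qquad \tilde u=\frac{u-g}{\phi_0}.
\end{equation}
In optimal transportation this is the change of variables of \cite{Liu,FKM}. With $J=D\tilde x$ we have
\[
Du=Dg+\tilde u\,D\phi_0+\phi_0J^T\tilde D\tilde u,\qquad w[u]=\phi_0\,J^T\tilde w[\tilde u]\,J,
\]
where $\tilde w$ is formed from a new matrix function $\tilde A$. This differs from $\phi_0^{-1}J^{-T}AJ^{-1}$ by terms affine in $(\tilde z,\tilde p)$. Hence the form of \eqref{eq}, condition \eqref{A3w}, segments and nullities are all preserved. The image of $B_r$ is uniformly convex when $r$ is small.

We call \eqref{nc} \emph{normal coordinates for $g$}, and we drop the tildes. In these coordinates $g=0$, its variations are the affine functions, and $g$-segments are straight. Consequently
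\begin{equation}\label{nf}
A=0,\quad A_z=0,\quad A_p=0\qquad\text{at every point }(x,0,0).
\end{equation}
This much does not use regularity. From \eqref{A3w}, splitting $p$ into components parallel and orthogonal to $\xi$, we get for bounded $p$
\begin{equation}\label{near}
A_{ij,kl}\,\xi_i\xi_jp_kp_l\ge-C|\xi|\,|p\cdot\xi|.
\end{equation}
Taylor's formula along $s\mapsto(x,0,sp)$ then gives
\begin{equation}\label{low}
A_{ij}(x,z,p)\xi_i\xi_j\ge-C\big(|z|\,|\xi|^2+|\xi|\,|p\cdot\xi|\big).
\end{equation}

We call a semiconvex function $u$ \emph{$A$-convex} if $w[u]\ge0$ almost everywhere. Viscosity subsolutions are $A$-convex. A \emph{support} of $u$ at $x_1$ is an $A$-affine function $g\le u$ with $g(x_1)=u(x_1)$. Part (c) of the next lemma is Loeper's maximum principle \cite{Loeper}.

\begin{lemma}\label{Lconv}
Let $r$ be small and let $u$ be $A$-convex.
\begin{enumerate}
\item[(a)] If $x_1\in B_r$ and $p\in\partial u(x_1)$, the $A$-affine function with one-jet $(x_1,u(x_1),p)$ is a support of $u$.
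\item[(b)] In normal coordinates, $u\le2\max\{u(a),u(b),0\}$ on each straight segment $[a,b]$.
\item[(c)] If $g_0,g_1,g$ are $A$-affine and agree at $x_1$, and $Dg(x_1)\in[Dg_0(x_1),Dg_1(x_1)]$, then $g\le\max\{g_0,g_1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be the restriction of $u$ to a line in normal coordinates. By \eqref{low} and semiconvexity,
\[
U''\ge-C(|U|+|U'|)
\]
in the sense of distributions. This holds first on almost every line in a given direction, and then on every line by approximation. So $U''+b_1U'+b_0U\ge0$ for some measurable coefficients with $|b_0|,|b_1|\le C$. On a short interval this operator satisfies the maximum principle, which gives (b). The kernel of its initial value problem is also positive there, so $U(0)=0$ and $U'(0+)\ge0$ imply $U(t)\ge0$ for $t>0$. In normal coordinates for the function in (a), this proves (a). For (c), apply (a) to $\max\{g_0,g_1\}$.
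\end{proof}

By (b), the contact set of a support is convex in the normal coordinates of that support. Also, if $u\le h$ on a set, with $h\ge0$, then $u\le2^nh$ on its convex hull.

The following estimate is proved by the method of \cite{TW,LT}.

\begin{lemma}\label{Lpog}
Let $r$ be small. Let $u$ be a smooth elliptic solution, and $g$ an $A$-affine function with $g<u$ on $\partial B_r$. Then
\[
(g-u)^\beta|D^2u|\le C\qquad\text{in }\{u<g\}.
\]
The constants $\beta$, $C$ and the admissible radius depend on $B$ only through a $C^2$ bound for $\log B$ at the one-jets of $u$.
\end{lemma}

\begin{proof}
Use normal coordinates for $g$, and put $\eta=-u$ and $w=w[u]$. Let $\{w^{ij}\}=w^{-1}$, and set
\[
\mathcal L=w^{ij}(D_{ij}-D_{p_k}A_{ij}\,D_k)-D_{p_k}(\log B)\,D_k,\qquad \mathcal T=\sum_iw^{ii}\ge c .
\]
Consider the maximum over $\{\eta>0\}$ and $|\xi|=1$ of
\[
\beta\log\eta+\log w_{\xi\xi}+\tfrac a2|Du|^2+b|x|^2 .
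\]
We may assume that at the maximum point $w$ is diagonal, $\xi=e_1$ and $w_{11}\ge1$. Differentiating the equation once gives $\mathcal Lu_k=O(\mathcal T)$. Hence, for small $r$,
\[
\mathcal L\tfrac12|Du|^2\ge w_{11}-C\mathcal T,\qquad \mathcal L|x|^2\ge\mathcal T,\qquad |\mathcal LA_{11}|\le C(w_{11}+\mathcal T).
\]
Differentiating twice, and using $u_{k1}=w_{11}\delta_{k1}+O(1)$ and $A_{ii,11}\ge0$ for $i>1$, we obtain
\[
\mathcal Lw_{11}\ge w^{ii}w^{jj}(D_1w_{ij})^2-Cw_{11}(w_{11}+\mathcal T).
\]
Since $|D_1w_{1i}-D_iw_{11}|\le Cw_{11}$, it follows that
\[
\mathcal L\log w_{11}\ge\frac12\sum_{i>1}w^{ii}(D_i\log w_{11})^2-C(w_{11}+\mathcal T).
\]
Next,
\[
p_kD_{p_k}A_{ii}-A_{ii}=\int_0^1sA_{ii,kl}(x,z,sp)p_kp_l\,ds-A_{ii}(x,z,0)\ge-C(|p_i|+|z|),
\]
by \eqref{nf} and \eqref{near}. Thus $\mathcal L\eta\ge-C-C\eta\mathcal T-Cw^{ii}|\eta_i|$, and
\[
\mathcal L\log\eta\ge-\frac C\eta-C\mathcal T-2w^{ii}\frac{\eta_i^2}{\eta^2}.
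\]
Suppose $a\ge1$ and $br\le1$. The vanishing of the gradient at the maximum point gives, for each $i>1$,
\[
2\beta w^{ii}\frac{\eta_i^2}{\eta^2}\le\frac4\beta w^{ii}(D_i\log w_{11})^2+\frac{Ca^2}\beta(w_{11}+\mathcal T).
\]
Choose $a$, then $\beta$, then $b$ large, and finally $r$ small. Adding our inequalities yields
\[
0\ge w_{11}-\frac C\eta-\frac C{\eta^2w_{11}} .
\]
So $\eta w_{11}\le C$ at the maximum point, and the lemma follows.
\end{proof}

We next solve the Dirichlet problem in small balls; compare \cite{MTW,Tru14}. We use the following global estimate. If $A$ is regular, $B$ is smooth and positive, and $r|A_p|$ is small, then smooth elliptic solutions in $B_r$ with given smooth boundary values have second derivatives bounded in terms of the data and a compact set containing their one-jets. This is \cite[Theorem 2.2]{Tru06}, since such a ball is $A$-bounded and uniformly $A$-convex. Its proof is given in \cite[Theorem 3.1]{TW} and \cite[Section 3 and Remark 3.2]{JTY}. In the boundary estimates of \cite{JTY}, dependence on $z$ only adds terms $O(\mathcal T)$ to the differentiated equation.

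\begin{lemma}\label{Ldir}
Let $r$ be small.
\begin{enumerate}
\item[(a)] If $v$ is a smooth elliptic solution and $u$ is a viscosity subsolution, then $u-v\le2\max_{\partial B_r}(u-v)^+$. If $u$ is a viscosity solution, then also $v-u\le2\max_{\partial B_r}(v-u)^+$.
\item[(b)] If $\varphi$ is $A$-convex, there is a viscosity solution with boundary values $\varphi$. It is the uniform limit on $\bar B_r$ of smooth elliptic solutions with one-jets near $\mathcal P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\omega=2-\Lambda|x-x_0|^2$, with $\Lambda$ large and $\Lambda r\le1$. Suppose $(u-v)/\omega$ has an interior maximum $\kappa>0$. Then $v+\kappa\omega$ touches $u$ from above. At that point the one-jets of $v$ and $v+\kappa\omega$ differ by at most $C\kappa$, so
\[
0\le w[v+\kappa\omega]\le w[v]-\kappa\Lambda I .
\]
Minkowski's determinant inequality now gives $\kappa\Lambda\le C\kappa$, which is false for large $\Lambda$. The second assertion follows in the same way, using $v-\kappa\omega$.

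(b) By dilation and mollification, approximate $\varphi$ by smooth functions $\varphi_j$ with $D^2\varphi_j\ge-CI$ and one-jets near $\mathcal P$. For a large constant $\Lambda_0$, independent of $j$ and $r$, the function $\underline v=\varphi_j+\Lambda_0(|x-x_0|^2-r^2)$ is a convex elliptic subsolution. Consider the problems
\[
\det w[v]=\theta B+(1-\theta)\det w[\underline v]\ \text{ in }B_r,\qquad v=\varphi_j\ \text{ on }\partial B_r,\qquad0\le\theta\le1 .
\]
The argument in (a) gives $v\ge\underline v$. It also shows that $\omega$ is a positive strict supersolution of the linearized equation, so the linearized problem is uniquely solvable.

The functions $v+C|x-x_0|^2\ge\underline v+C|x-x_0|^2$ are convex and agree on $\partial B_r$. So the gradient image of the first lies in that of the second. Hence the one-jets of $v$ stay within $Cr$ of those of $\varphi_j$. The global estimate quoted above and the method of continuity \cite[Chapter 17]{GT} now give a smooth solution $v_j$ for $\theta=1$. By (a), the $v_j$ converge uniformly, and their limit is a viscosity solution.
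\end{proof}

By Lemma \ref{Ldir}, every viscosity solution $u$ is locally a uniform limit of smooth ones. Lemma \ref{Lpog} and the Evans-Krylov and Schauder estimates therefore show that
\begin{equation}\label{sm}
u\text{ is smooth and elliptic in }\{u<g\},\text{ if }g\text{ is $A$-affine and }g<u\text{ on }\partial B_r .
\end{equation}
From this we deduce a form of Caffarelli's localization theorem \cite{Caf90}.

\begin{lemma}\label{Lloc}
Let $u$ be a viscosity solution and $g$ a support at $x_1\in B_r$. Then either $u$ is smooth near $x_1$, or all extreme points of the contact set $\Gamma=\{u=g\}$, taken in normal coordinates, lie on $\partial B_r$.
\end{lemma}

\begin{proof}
Exposed points are dense among extreme points. So suppose $\Gamma$ has an exposed point $x_2\in B_r$, with $l\cdot(x-x_2)<0$ on $\Gamma\setminus\{x_2\}$. The $A$-affine function with one-jet $(x_2,\varepsilon\delta,\varepsilon l)$ equals $\varepsilon(\delta+l\cdot(x-x_2))+O(\varepsilon^2)$. If $\delta>0$ and then $\varepsilon>0$ are small, it is less than $u$ on $\partial B_r$ and greater than $u$ at $x_2$. By \eqref{sm}, $u$ is smooth near $x_2$, and $D^2u(x_2)>0$ by \eqref{nf}. Since $\Gamma$ is convex, $\Gamma=\{x_2\}$, and so $x_2=x_1$.
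\end{proof}

\section{Estimates along contact segments}

We will compare an upper and a lower bound for the volume of the sets $\{u\le h\}$. The upper bound is the analogue of a standard lemma for the Monge-Amp\`ere equation.

\begin{lemma}\label{Lvol}
In normal coordinates, let $u$ be a viscosity subsolution with $0\le u\le h$ on a convex set $E$. Then $|E|\le Ch^{n/2}$.
\end{lemma}

\begin{proof}
By John's lemma we may assume $E=x_1+T(B_1)$, with $T$ linear and $\|T\|\le1$. Let $Q=2h|T^{-1}(x-x_1)|^2$. Then $u-Q$ has an interior maximum in $E$. At that point $p=DQ$ is a gradient of $u$, and $|p\cdot\xi|\le4h|T^{-1}\xi|$. Since $|\xi|\le|T^{-1}\xi|$, \eqref{low} gives
\[
0\le\big(D_{ij}Q-A_{ij}(x,u,p)\big)\xi_i\xi_j\le Ch|T^{-1}\xi|^2 .
\]
Taking determinants, $\inf B\le Ch^n(\det T)^{-2}$.
\end{proof}

For the lower bound we need a property of convex functions. It fails for functions that are merely nonnegative, such as $(p_2-p_1^2)^2$.

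\begin{lemma}\label{Lcvx}
Let $\psi(p',p'')$ be smooth and convex near the origin, with $\psi(0)=0$ and $D\psi(0)=0$. Suppose the kernel of $D^2\psi(0)$ is $\{p''=0\}$. Then $\psi\ge c|p''|^2$ near the origin, for some $c>0$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector in the kernel. As $\psi_{ee}$ is smooth and nonnegative, Glaeser's inequality gives $|D\psi_{ee}|\le C\sqrt{\psi_{ee}}$ near $0$. Since $D\psi(0)=0$ and $D\psi_e(0)=0$, the Cauchy-Schwarz inequality yields
\[
|D\psi(se)|\le C\int_0^s(s-\tau)\sqrt{\psi_{ee}(\tau e)}\,d\tau
\le Cs\Big(\int_0^s(s-\tau)\psi_{ee}(\tau e)\,d\tau\Big)^{1/2}=Cs\sqrt{\psi(se)} .
\]
Now $\psi$ is uniformly convex in $p''$, so
\[
\psi(p',p'')\ge\psi(p',0)-C|p'|\,|p''|\sqrt{\psi(p',0)}+2c|p''|^2 .
\]
This is at least $c|p''|^2$ when $|p'|$ is small.
\end{proof}

In normal coordinates, after a rigid motion, consider a segment $S=\{te_n:|t|\le\ell\}$ with midpoint in the interior of the domain. Its nullity $k$ is the dimension of
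\[
N=\{\eta\perp e_n:\ A_{nn,ij}(te_n,0,0)\eta_i\eta_j=0\text{ for }|t|\le\ell\}.
\]
We write
\begin{equation}\label{split}
x=(\hat x,x_n),\qquad \hat x=(x',x'')\in\mathbb R^k\times\mathbb R^{n-1-k},
\end{equation}
and similarly for $p$, with the axes chosen so that $N=\{p''=0,\ p_n=0\}$. The next lemma is the main step.

\begin{lemma}\label{Lquad}
Let $u\ge0$ be $A$-convex and vanish on $S$. Then $\partial u(0)\subset N$, and
\[
u(0,x'',0)\le C|x''|^2\qquad\text{for small }x'',
\]
where $C$ may depend on $S$.
\end{lemma}

\begin{proof}
Let $g_{z,p}$ be the $A$-affine function with one-jet $(0,z,p)$. Since the variations of the zero function are affine, $g_{0,p}(x)=p\cdot x+O(|p|^2)$. By the implicit function theorem, for small $p$,
\[
g_{0,p}(\pm\ell e_n)=a_\pm(p)\big(\pm p_n+\psi_\pm(\hat p)\big),
\]
where $a_\pm$ and $\psi_\pm$ are smooth, $a_\pm(0)=\ell$, and $\psi_\pm=O(|\hat p|^2)$. By Lemma \ref{Lconv}(c) the sets $\{p:g_{0,p}(\pm\ell e_n)\le0\}$ are convex near $0$. Hence $\psi_\pm$ are convex and nonnegative.

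Integrate the equation $D_{nn}g_{0,p}=A_{nn}$ twice along $S$, with $p_n=0$. Using \eqref{nf} we find
\[
\psi_\pm(\hat p)=\frac1{2\ell}\int_0^\ell(\ell-t)\sum_{i,j<n}A_{nn,ij}(\pm te_n,0,0)\,p_ip_j\,dt+O(|\hat p|^3).
\]
The integrand is nonnegative, so the Hessian of $\psi=\psi_++\psi_-$ at $0$ has kernel exactly $N$. By Lemma \ref{Lcvx}, $\psi\ge c|p''|^2$ near $0$.

Now let $g$ be a support of $u$ at a point near $0$. Since $g\le u=0$ on $S$, we have $g=g_{-\zeta,p}$ with $\zeta\ge0$, and $g_{0,p}(\pm\ell e_n)\le C\zeta$. The vector $p$ need not be small. However, for a small fixed $\theta>0$, Lemma \ref{Lconv}(c) gives
\[
g_{0,\theta p}(\pm\ell e_n)\le\max\{0,g_{0,p}(\pm\ell e_n)\}\le C\zeta .
\]
Thus $\pm\theta p_n+\psi_\pm(\theta\hat p)\le C\zeta$ for both signs, and therefore
\begin{equation}\label{key}
|p_n|+|p''|^2\le C\zeta .
\end{equation}
For a support at $0$ we have $\zeta=0$, which proves $\partial u(0)\subset N$. For a support at $x=(0,x'',0)$, \eqref{key} gives
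\[
u(x)=g(x)\le-\zeta+p''\cdot x''+C|x''|^2\le C|x''|^2 .\qedhere
\]
\end{proof}

In the borderline case of nullity one we pass to an extreme subgradient. This device is used by Mooney \cite{Mooney} in his proof of Caffarelli's bound \cite{Caf93} for the dimension of contact sets when $A\equiv0$.

\begin{theorem}\label{Tseg}
Let $u$ be a viscosity subsolution which agrees with a support $g$ along a $g$-segment $S$. Let $x_1\in B_r$ be an interior point of $S$.
\begin{enumerate}
\item[(a)] Every support $g_1$ at $x_1$ agrees with $u$ on $S$, and $S$ is a $g_1$-segment.
\item[(b)] If $Dg_1(x_1)$ is an extreme point of $\partial u(x_1)$, then a neighbourhood of $x_1$ in $S$ has nullity at least two as a $g_1$-segment.
\item[(c)] If $u-g\le C|x-x_1|^{1+\alpha}$ near $x_1$, with $\alpha>0$, then $\alpha\le1-2/(m(A)+1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Use normal coordinates for $g$, with $x_1=0$ and $S$ on the $x_n$ axis. The function $G(t)=g_1(te_n)$ is nonpositive and vanishes at $0$, so $G'(0)=0$. The proof of Lemma \ref{Lconv}, applied to $g_1$, gives $G\ge0$. Hence $G\equiv0$. It follows that on $S$,
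\[
D_ng_1=0,\qquad A_{nn}(x,0,Dg_1)=D_{nn}g_1=0 .
\]
By \eqref{low}, $A_{nn}(x,0,(\hat p,0))\ge0$. So $Dg_1$ is a minimum point of this function of $\hat p$, and $D_{p_i}A_{nn}(x,0,Dg_1)=0$ on $S$ for $i<n$. Each variation $\phi$ of $g_1$ therefore satisfies on $S$ the ordinary differential equation
\[
D_{nn}\phi=D_zA_{nn}\,\phi+D_{p_n}A_{nn}\,D_n\phi .
\]
So the restrictions of the variations to $S$ span a space of dimension at most two. Hence $n-1$ independent variations vanish on $S$.

(b) By (a) we may assume $g_1=g$. Shrink $S$ so that $x_1=0$ is its midpoint, and suppose that its nullity is $k\le1$. We claim that, for a suitable choice of $e_1$,
\[
u(se_1)=o(s)\ \text{ as }s\downarrow0,\qquad u(se_j)\le Cs^2\ \text{ for }1<j<n .
\]
If $k=0$ this follows from Lemma \ref{Lquad}. If $k=1$, that lemma gives the second assertion and shows that $\partial u(0)$ is an interval in $N=\mathbb Re_1$. Since $0$ is an extreme point of this interval, we can orient $e_1$ so that $p_1\le0$ on $\partial u(0)$. This gives the first assertion.

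For small $h$ we therefore have $u\le h$ at the points
\[
\pm\ell e_n,\qquad \pm c\sqrt h\,e_j\ \ (1<j<n),\qquad s_he_1,
\]
where $s_h/h\to\infty$ as $h\to0$. On their convex hull $u\le2^nh$. The volume of this hull is at least $cs_hh^{(n-2)/2}$, which contradicts Lemma \ref{Lvol}.

(c) With the same normalization, let $k\le m(A)$ be the nullity. Now use the points $\pm\ell e_n$, the points $\pm ch^{1/(1+\alpha)}e_j$ for $j\le k$, and the points $\pm c\sqrt h\,e_j$ for $k<j<n$. Lemmas \ref{Lvol} and \ref{Lquad} give, on letting $h\to0$,
\[
\frac k{1+\alpha}+\frac{n-1-k}2\ge\frac n2 .
\]
This says that $\alpha\le1-2/(k+1)$.
\end{proof}

We can now prove the regularity assertions of our theorems.

\begin{proof}[Proof that {\rm(i)} implies {\rm(ii)} and {\rm(iii)} in Theorem \ref{T1}]
Let $m(A)\le1$. Contact sets are convex in normal coordinates, and $\partial u(x_1)$ always has an extreme point. So by Theorem \ref{Tseg}(b), each support of a viscosity subsolution at a point of $B_r$ touches it at that point only. Assertion (iii) now follows from Lemma \ref{Lloc}.

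Suppose (ii) fails. Then there are solutions $u_j$ in balls $B_\rho(x_j)$, with one-jets in $K$ and uniformly controlled right hand sides $B_j\ge\lambda>0$, such that $|D^2u_j(x_j)|\to\infty$. The $u_j$ are uniformly Lipschitz and semiconvex. Along a subsequence, $x_j\to x_0$ and $u_j\to u$ uniformly near $x_0$. The limit $u$ has one-jets in $K$ and is a viscosity subsolution for the right hand side $\lambda$.

Let $r$ be small, and let $g$ be a support of $u$ at $x_0$. We have shown that $g<u$ on $\partial B_r$. Let $g_h$ be the $A$-affine function with one-jet $(x_0,u(x_0)+h,Dg(x_0))$. For a small fixed $h>0$ and all large $j$,
\[
g_h<u_j\ \text{ on }\partial B_r,\qquad (g_h-u_j)(x_j)\ge h/2 .
\]
Lemma \ref{Lpog} then bounds $D^2u_j(x_j)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}{\rm(a)}]
Suppose $u$ is not smooth in $B_r$. By Lemma \ref{Lloc} it agrees with a support $g$ on a $g$-segment $S$ whose ends $x_\pm$ lie on $\partial B_r$. Use normal coordinates for $g$, with $S$ on the $x_n$ axis. The boundary values of $u$ are nonnegative, of class $C^{1,\alpha}$, and vanish at $x_\pm$. So $u\le C|x-x_\pm|^{1+\alpha}$ on the boundary.

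By strict convexity of the domain, $S$ meets the boundary transversally. Applying Lemma \ref{Lconv}(b) on lines parallel to $S$, we get $u\le C|\hat x|^{1+\alpha}$ near the midpoint of $S$. This contradicts Theorem \ref{Tseg}(c).
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{T3}]
A differentiable semiconvex function is $C^1$. So suppose a viscosity solution $u$ is not differentiable at $x_0$. By Lemma \ref{Lloc}, $x_0$ is not an extreme point of the contact set of a support at $x_0$. Hence it is an interior point of a contact segment $S$. The convex set $\partial u(x_0)$ has two distinct extreme points. By Theorem \ref{Tseg}(a),(b), the corresponding supports form a crease along a short subarc of $S$.
\end{proof}

\begin{remark}
Theorem \ref{Tseg} uses only a positive lower bound for $B$. Thus, when $m(A)\le1$, solutions with measurable right hand sides bounded below are also strictly convex, without any boundary condition. Strict convexity is the starting point of the local $C^{1,\alpha}$ theory in \cite{FKM,GK}.
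\end{remark}

\section{Singular solutions and some applications}

In this section we prove the remaining assertions of Theorems \ref{T1}--\ref{T3}, and then consider examples. We begin by adapting Pogorelov's example \cite{Pog}. The point is that \eqref{null} is assumed only along one segment, and only at the one-jets of one $A$-affine function.

\begin{lemma}\label{Lsub}
Let $A$ be integrable and regular. Let $x_0$ be an interior point of a $g$-segment $S$ of nullity $k\ge2$, and put $q=2k/(k+1)$. Use normal coordinates for $g$, split as in \eqref{split}. Then, if $M$ is large,
\[
\underline u=(1+Mx_n^2)H,\qquad H=|x'|^q+|x''|^2,
\]
is a viscosity subsolution of \eqref{eq} near $x_0=0$.
\end{lemma}

\begin{proof}
By \eqref{low}, the smooth function $f(x,\hat p)=A_{nn}(x,0,(\hat p,0))$ is nonnegative. When $\hat x=0$ and $p''=0$, \eqref{nf} and \eqref{null} give $f=O(|p'|^3)$. Being nonnegative, it is then $O(|p'|^4)$. By Glaeser's inequality $\sqrt f$ is locally Lipschitz, so $\sqrt f\le C(|p'|^2+|p''|+|\hat x|)$. Set
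\[
a=|\hat x|^2+|z|+|p'|^4+|p''|^2+|p_n| .
\]
Since also $|A|\le C(z^2+|p|^2)$ by \eqref{nf}, we obtain near the zero jet
\[
A_{nn}\le Ca,\qquad |A|\le C\sqrt a .
\]

We restrict to $|x_n|\le1/M$. In what follows $C$ and $c$ do not depend on $M$. As $k\ge2$, we have $4(q-1)\ge q$. Hence $a\le CH$ at the one-jets of $\underline u$. Where $x'\ne0$, the Hessian of $H$ in the variables $\hat x$ satisfies
\[
D^2H\ge cI,\qquad (D^2H)^{-1}DH\cdot DH\le CH,\qquad \det D^2H\ge c|x'|^{k(q-2)}=c|x'|^{-q}\ge\frac cH .
\]
Let $w=w[\underline u]$, and let $\hat w$ be its block in the variables $\hat x$. For small $H$,
\[
\hat w\ge\tfrac12D^2H,\qquad w_{in}=2Mx_nD_iH+O(\sqrt H)\ \ (i<n),\qquad w_{nn}\ge(2M-C)H .
\]
So the Schur complement of $\hat w$ is at least $(2M-C)H$. For large $M$ this gives $w>0$ and $\det w\ge c(2M-C)\ge B$.

At points where $x'=0$, no $C^2$ function touches $\underline u$ from above, because $q<2$. Finally $\underline u\in C^{1,q-1}\cap W^{2,1}$, so the bound $w>0$ almost everywhere shows that $\underline u$ is semiconvex.
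\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}{\rm(b)}]
Apply Lemma \ref{Lsub} with $k=m$, so that $q-1=\alpha_m$. For small $r$, let $u$ be the solution given by Lemma \ref{Ldir}(b) with $\varphi=\underline u$. By Lemma \ref{Ldir}(a), applied to the smooth approximating solutions, $u\ge\underline u\ge|x'|^q$.

The segment $S$ meets $\partial B_r$ at two points, where $u=0$. By Lemma \ref{Lconv}(b), $u=0$ between them, and in particular $u(0)=0$. Hence $u$ is not $C^{1,\alpha}$ near $0$ for any $\alpha>q-1$.
\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{T3}]
Let $g_0,g_1,S$ be a crease at $x_0$, and take $P=[Dg_0(x_0),Dg_1(x_0)]$. Let $\underline u_i\ge g_i$ be the subsolutions of Lemma \ref{Lsub}, written in the original variables. Solve the Dirichlet problem in $B_r$ with $\varphi=\max\{\underline u_0,\underline u_1\}$. As in the preceding proof, $u\ge\max\{g_0,g_1\}$, with equality on $S$. So $u$ is not differentiable at $x_0$.
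\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{T1}]
Suppose (i) fails. If $A$ is regular, then $m(A)\ge2$. The solution in Theorem \ref{T2}(b) then violates (iii), and the smooth solutions converging to it violate (ii).

It remains to treat the case where $A$ is not regular. Here we build a solution of Heinz-Lewy type \cite{Schulz}. In normal coordinates, after a rotation, we may assume
\[
A_{nn,11}(0,0,0)=-\gamma<0 .
\]
Write $y=(x_2,\dots,x_n)$ and $y'=(x_2,\dots,x_{n-1})$. We look for $u$ through its partial Legendre transform $v(s,y)$, so that
\[
x_1=v_s,\qquad u=sv_s-v,\qquad Du=(s,-D_yv).
\]
Where $F=v_{ss}>0$, we have $w_{11}=(1-A_{11}F)/F$. The Schur complement of $w_{11}$ in $w[u]$ is
\[
W_{ij}=-v_{ij}-A_{ij}-\frac{A_{11}v_{si}v_{sj}+A_{1i}v_{sj}+A_{1j}v_{si}+A_{1i}A_{1j}F}{1-A_{11}F},\qquad i,j\ge2 .
\]
The equation $\det w[u]=1$ therefore becomes
\begin{equation}\label{leg}
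(1-A_{11}F)\det W=F,
\end{equation}
which makes sense also where $F=0$. With $\mu=\gamma/4$ and a parameter $\varepsilon$, prescribe on $\{x_n=0\}$ the Cauchy data
\[
v=\frac\varepsilon2s^2+\frac\mu{12}s^4+\frac\mu2s^2|y'|^2-\frac12|y'|^2,\qquad v_n=0 .
\]
At $(s,y,\varepsilon)=0$, equation \eqref{leg} reads $-v_{nn}=0$, and it can be solved for $v_{nn}$ nearby. So the Cauchy problem has a formal power series solution in $(s,y,\varepsilon)$. By Borel's lemma there is a smooth $v$ with these Cauchy data which satisfies \eqref{leg} up to an error vanishing to infinite order at $(s,y,\varepsilon)=0$.

On the line $y=0$, $\varepsilon=0$, we have $F=\mu s^2$, and by \eqref{nf}, $A=O(s^2)$ and $A_{nn}=-\frac\gamma2s^2+O(s^3)$. Also $W_{ij}=\delta_{ij}+O(s^2)$ and $W_{in}=O(s^2)$ for $1<i,j<n$. So \eqref{leg} gives
\[
v_{nn}=\Big(\frac\gamma2-\mu\Big)s^2+O(s^3),
\]
that is, $F_{nn}(0)=\gamma/2$. Together with the Cauchy data, this shows that near the origin, for $\varepsilon\ge0$,
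\[
F\ge c(\varepsilon+s^2+|y|^2).
\]
Consequently $B_\varepsilon=(1-A_{11}F)\det W/F$ is close to $1$. It is bounded in every $C^j$ norm as a function of $(s,y)$, and it converges smoothly to a positive function $B_0$ as $\varepsilon\downarrow0$. We regard $B_\varepsilon$ as a function of $(p_1,x_2,\dots,x_n)$, and extend it to $\mathcal U$ by a cutoff.

For $\varepsilon>0$ we have $\det W>0$, and the block of $W$ in the variables $y'$ is close to the identity, so $W>0$. Moreover $v_s$ is increasing in $s$, with $v_{ss}\ge cs^2$. Hence $v$ defines, on a fixed neighbourhood of $0$, a smooth elliptic solution $u_\varepsilon$ with right hand side $B_\varepsilon$ and with one-jets in a fixed compact convex subset of $\mathcal U$. Since $D_{11}u_\varepsilon(0)=1/\varepsilon$, assertion (ii) fails.

As $\varepsilon\downarrow0$, the $u_\varepsilon$ converge uniformly to a viscosity solution with right hand side $B_0$. On the $x_1$ axis this solution is a positive multiple of $|x_1|^{4/3}$. So (iii) fails as well.
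\end{proof}

We turn to applications. A prescribed Jacobian equation
\[
|\det DY(\cdot,u,Du)|=\psi(\cdot,u,Du),\qquad \det Y_p\ne0,
\]
has the form \eqref{eq} for elliptic solutions, with $A=-Y_p^{-1}(Y_x+Y_z\otimes p)$; see \cite[Section 4]{JTY}. Whenever this matrix is symmetric it is integrable. Indeed, on a level set of $Y$, the kernel of the form $\theta=dz-p\cdot dx$ is spanned by the fields $\partial_{x_i}+p_i\partial_z+A_{ji}\partial_{p_j}$. Symmetry of $A$ says that $d\theta$ vanishes on this kernel, and the Frobenius theorem then provides the $A$-affine functions. Our theorems thus apply to all such equations, and in particular to the generated Jacobian equations of \cite{Tru14}.

In optimal transportation, $Y$ is defined by $D_xc(x,Y)=p$, and $A=D^2_xc(x,Y)$. Normal coordinates for $g=c(\cdot,y)$ are given, up to an affine map, by $D_yc(\cdot,y)$. Expanding $c(\cdot,y+s\eta)$ to second order in $s$, we obtain the following description of the nullity. If $D_yc(x(t),y)$ is affine in $t$, the nullity of the segment $x(t)$ is the dimension of the space of vectors $\eta$ such that
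\begin{equation}\label{cost}
D_yc(x(t),y)\cdot\eta\ \text{ is constant}\qquad\text{and}\qquad D^2_yc(x(t),y)\eta\cdot\eta\ \text{ is affine in }t .
\end{equation}
We conclude with two examples from \cite{MTW,TW} in which A3 fails.

\smallskip
\noindent\textbf{The inverse square cost.} For $c=-\frac12|x-y|^{-2}$ we have, for $p\ne0$,
\[
A=|p|^{4/3}I-4|p|^{-2/3}p\otimes p .
\]
For orthonormal $\xi,\eta$, put $a=(p\cdot\xi)^2/|p|^2$ and $b=(p\cdot\eta)^2/|p|^2$, so that $a+b\le1$. Direct calculation gives
\[
A_{ij,kl}\xi_i\xi_j\eta_k\eta_l=\frac49|p|^{-2/3}\big[(1-4a)^2+(1-a-b)(2+16a)\big].
\]
This vanishes precisely when $a=1/4$ and $\eta$ lies in the plane of $p$ and $\xi$. So A3 fails at every point, while $m(A)\le1$. By Theorem \ref{T1}, the interior estimate holds and viscosity solutions are smooth, in every dimension.

\smallskip
\noindent\textbf{Quadratic cost between convex graphs.} Let $n\ge3$, and let
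\[
c(x,y)=x\cdot y+f(x)h(y),
\]
where $f,h$ are smooth convex functions on convex domains, with $\sup|Df|\,\sup|Dh|<1$. Then $A=h(Y)D^2f$, and
\[
A_{ij,kl}\xi_i\xi_j\eta_k\eta_l=\frac{D^2f(\xi,\xi)\,D^2h(Y_p\eta,Y_p\eta)}{1+Df\cdot Dh}\ge0 .
\]
Here $D_yc=x+f(x)Dh(y)$ and $D_y^2c=f(x)D^2h(y)$. If $f(x(t))$ is affine in $t$ along a segment, then $x(t)$ is a straight line, and by \eqref{cost} the nullity is $n-1$. Otherwise \eqref{cost} requires $\eta\in\ker D^2h(y)$. Hence \emph{the interior estimate holds if and only if $f$ is strictly convex and $D^2h$ has rank at least $n-1$ everywhere.}

The criterion is therefore not symmetric in the source and target variables. The Hessian of $f$ may vanish to infinite order without harm, whereas $f=|x|^2$ and $h=|y|^4$, on small balls about the origin, give singular solutions.

These solutions are nevertheless $C^1$, as are all solutions when $f$ and $h$ are both strictly convex. To see this, suppose there is a crease. By the proof of Theorem \ref{Tseg}(a), the convex function $A_{nn}(x,0,(\hat p,0))$ vanishes at both gradients, and hence between them. So the form above vanishes on the segment joining the two one-jets, with $\xi$ tangent to $S$ and $\eta=Dg_1-Dg_0$. Since $f$ is strictly convex, there are points of $S$ arbitrarily near $x_0$ where $D^2f(\xi,\xi)>0$. At such a point $h(Y)$ is affine along the segment of gradients, and so is $Y=p-h(Y)Df$. This contradicts the strict convexity of $h$, and Theorem \ref{T3} applies.

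\begin{remark}
Our argument relies on $A$-affine supports, and we have not settled the case of a matrix function which is not integrable. There the interior estimate holds under A3 by \cite{MTW}. We do not know whether it still holds in all dimensions when the form \eqref{A3w} is allowed one zero eigenvalue.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Caf90} L. A. Caffarelli, A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict convexity, Ann. of Math. 131 (1990), 129--134.

\bibitem{Caf93} L. A. Caffarelli, A note on the degeneracy of convex solutions to Monge Amp\`ere equation, Comm. Partial Differential Equations 18 (1993), 1213--1217.

\bibitem{FKM} A. Figalli, Y.-H. Kim and R. J. McCann, H\"older continuity and injectivity of optimal maps, Arch. Ration. Mech. Anal. 209 (2013), 747--795.

\bibitem{FL} A. Figalli and G. Loeper, $C^1$ regularity of solutions of the Monge-Amp\`ere equation for optimal transport in dimension two, Calc. Var. Partial Differential Equations 35 (2009), 537--550.

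\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.

\bibitem{GK} N. Guillen and J. Kitagawa, Pointwise estimates and regularity in geometric optics and other generated Jacobian equations, Comm. Pure Appl. Math. 70 (2017), 1146--1220.

\bibitem{Heinz} E. Heinz, On elliptic Monge-Amp\`ere equations and Weyl's embedding problem, J. Analyse Math. 7 (1959), 1--52.

\bibitem{JLLS} F. Jiang, J. Liu, J. Lu and C. Sun, Global regularities for the Dirichlet problem of Monge-Amp\`ere type equations, arXiv:2611.32891.

\bibitem{JTY} F. Jiang, N. S. Trudinger and X.-P. Yang, On the Dirichlet problem for Monge-Amp\`ere type equations, Calc. Var. Partial Differential Equations 49 (2014), 1223--1236.

\bibitem{Liu} J. Liu, H\"older regularity of optimal mappings in optimal transportation, Calc. Var. Partial Differential Equations 34 (2009), 435--451.

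\bibitem{LT} J. Liu and N. S. Trudinger, On Pogorelov estimates for Monge-Amp\`ere type equations, Discrete Contin. Dyn. Syst. 28 (2010), 1121--1135.

\bibitem{Loeper} G. Loeper, On the regularity of solutions of optimal transportation problems, Acta Math. 202 (2009), 241--283.

\bibitem{MTW} X.-N. Ma, N. S. Trudinger and X.-J. Wang, Regularity of potential functions of the optimal transportation problem, Arch. Ration. Mech. Anal. 177 (2005), 151--183.

\bibitem{Mooney} C. Mooney, Partial regularity for singular solutions to the Monge-Amp\`ere equation, Comm. Pure Appl. Math. 68 (2015), 1066--1084.

\bibitem{OAI} OpenAI, Uniform bi-H\"older transport from weak MTW, preprint, 2026, github.com/openai/math.

\bibitem{Pog} A. V. Pogorelov, The Minkowski Multidimensional Problem, Winston, 1978.

\bibitem{Rankin} C. Rankin, Strict convexity and $C^1$ regularity of solutions to generated Jacobian equations in dimension two, Calc. Var. Partial Differential Equations 60 (2021).

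\bibitem{Schulz} F. Schulz, Regularity Theory for Quasilinear Elliptic Systems and Monge-Amp\`ere Equations in Two Dimensions, Lecture Notes in Math. 1445, Springer, 1990.

\bibitem{Tru06} N. S. Trudinger, Recent developments in elliptic partial differential equations of Monge-Amp\`ere type, Proc. ICM Madrid 2006, Vol. III, 291--301.

\bibitem{Tru14} N. S. Trudinger, On the local theory of prescribed Jacobian equations, Discrete Contin. Dyn. Syst. 34 (2014), 1663--1681.

\bibitem{TW} N. S. Trudinger and X.-J. Wang, On the second boundary value problem for Monge-Amp\`ere type equations and optimal transportation, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 8 (2009), 143--174.

\bibitem{Urbas} J. Urbas, Regularity of generalized solutions of Monge-Amp\`ere equations, Math. Z. 197 (1988), 365--393.

\end{thebibliography}

\end{document}
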